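# Augmenting paths in general graphs are in NC: Lovász's unique matching conjecture and proof nets with Mix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic circuits of polynomial size and logarithmic depth, with unbounded fan-in, that find a shortest augmenting path in an arbitrary graph. More generally, they verify and update minimum-weight perfect matchings with weights written in binary. As a consequence, deciding whether a graph has exactly one perfect matching is in NC². This proves a conjecture of Lovász from the 1980s. We also show that the hypothesis of Yeo's theorem and the Danos–Regnier criterion for multiplicative linear logic with Mix can be tested in AC¹, and that a whole sequentialization of a proof net can be computed in AC¹.

## 1. Introduction

Di Guardia, Laurent, Tortora de Falco and Vaux Auclair [DLTV] derive Yeo's theorem, Kotzig's theorem and the sequentialization of proof nets from one statement: a locally colored graph with no alternating cycle has a splitting vertex. Removing such vertices one at a time decomposes the graph, and turns a proof net into a sequent derivation. Is this process inherently sequential? Can its hypothesis even be checked in parallel?

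For multiplicative linear logic (MLL) without Mix, correctness of proof nets is NL-complete [JM]. With Mix, Nguyễn [Ng] showed that correctness is equivalent to the uniqueness of a given perfect matching. He observed that an NC algorithm would therefore settle the following problem (see [KVV, GKT, HMT, Ng]).

> **Conjecture (Lovász).** Deciding whether a graph has exactly one perfect matching is in NC.

The obstacle is a basic one. No NC algorithm was known for finding even a single alternating path between given vertices of a non-bipartite graph.

### Previous results

- **Bipartite graphs.** Kozen, Vazirani and Vazirani [KVV] proved the conjecture for bipartite graphs; see also [HMT]. In 2026, Chatterjee, Ghosh, Gurjar, Raj and Thierauf [CGGRT] placed bipartite matching itself in NC; see also [KS]. Their criterion rests on Hall's condition and does not handle odd sets.
- **Other special cases.** Planar perfect matching is in NC [AV, Sa]. Perfect matchings can also be found in NC under the *promise* that there is only one [RV], or only polynomially many [AHT].
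- **General graphs.** Uniqueness of a given perfect matching can be tested in sequential linear time [GKT]. For this problem, for augmenting paths and for MLL+Mix correctness, the best parallel bounds came from general matching algorithms. They were randomized NC [MVV], and deterministic depth $O(\log^3 n)$ with $n^{O(\log^2 n)}$ processors [ST].

### New results

AC¹ denotes the problems and functions computed by logspace-uniform circuits of polynomial size, logarithmic depth and unbounded fan-in. One has NL ⊆ AC¹ ⊆ NC². The class contains the logspace functions and is closed under composition and under polynomially many parallel calls. Graphs are finite and loopless, and may have parallel edges.

**Theorem 1.** *There is an AC¹ algorithm that, given a graph $G$, integer edge weights in binary, and a perfect matching $M$, does the following.*

- *(a) It decides whether $M$ has minimum weight, and outputs a lighter perfect matching if not.*
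- *(b) If $M$ has minimum weight, then for all vertices $u\ne v$ it outputs a minimum-weight perfect matching of $G-u-v$, or reports that there is none.*

**Theorem 2.**

- *(a) Lovász's conjecture holds: deciding whether a graph has exactly one perfect matching, and finding it, is in NC². Testing whether a given perfect matching is unique is in AC¹.*
- *(b) Given any matching in any graph, one can find in AC¹ a shortest augmenting path, or report that the matching is maximum.*
- *(c) In an undirected graph with integer weights in binary, one can detect in AC¹ a negative cycle and, if there is none, find shortest paths between all pairs.*
- *(d) For some constant $c>0$, a maximum matching in an $n$-vertex simple graph can be found deterministically in parallel time $O(n^{1-c})$ with polynomially many processors.*

**Theorem 3.**

- *(a) One can decide in AC¹ whether a locally colored graph has a cusp-free (that is, alternating) cycle. If it has none, one can compute in AC¹ an ordering $v_1,\dots,v_n$ of its vertices in which each $v_i$ is splitting in the subgraph induced by $v_i,\dots,v_n$.*
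- *(b) Correctness of MLL+Mix proof structures is in AC¹. A sequent derivation of a correct structure can be computed in AC¹.*

To my knowledge, none of the problems placed in NC here was known to be in NC. For binary weights I know of no earlier randomized NC algorithm either.

### The idea

Shortest paths in digraphs are found in parallel by doubling, because subpaths of shortest paths are shortest. This fails for alternating paths in non-bipartite graphs.

We prove a substitute. Edmonds' dual solution draws non-crossing chords on an optimal alternating path. Any part of the path that is cut off by at most two of these chords is optimal for a matching problem specified by at most eight vertices. There are only polynomially many such problems, and the path can be assembled from their solutions in logarithmically many rounds.

The dual solution is used only in the analysis. The assembly follows the classical balancing of formulas and parse trees [Br, Ru].

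## 2. The algorithm

Let $G=(V,E)$ have $n$ vertices, weights $w$ and a perfect matching $M$. Write $V(F)$ for the set of ends of an edge set $F$, and $\delta(S)$ for the set of edges with exactly one end in $S$.

**Normalization.** Let $\mu(x)$ be the weight of the $M$-edge at $x$. Replace the weight of each edge $e=xy$ by $2w(e)-\mu(x)-\mu(y)$. For any fixed $T\subseteq V$, this applies the same increasing affine map to the weights of all perfect matchings of $G-T$.

Next, number the edges of $E\setminus M$ as $e_1,\dots,e_m$ and replace $w(e_i)$ by $2^m w(e_i)+2^{i-1}$. This preserves strict inequalities between weights of edge sets. So a matching that is optimal for the new weights is optimal for the old ones. We now have:

- **(N1)** $w=0$ on $M$.
- **(N2)** Distinct subsets of $E\setminus M$ have distinct weights.

If $M$ had minimum weight originally, we also have:

- **(N3)** Every perfect matching of $G$ has weight at least $0$.

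**Subproblems.** Say that $F\subseteq E\setminus M$ *solves* $T\subseteq V$ if $F$ is a matching, $V(F)\cap T=\emptyset$, and $V(F)\cup T=V(R)$ for some $R\subseteq M$. In that case $F\cup(M\setminus R)$ is a perfect matching of $G-T$ of weight $w(F)$. Every perfect matching $N$ of $G-T$ arises in this way, from $F=N\setminus M$.

If $T$ has a solution, let $\mathrm{opt}(T)$ be the lightest one. It is unique by (N2). Call $F$ **good** if $F=\mathrm{opt}(T)$ for some $T$ with $|T|\le 8$.

**The procedure.** Let $\mathcal A_0$ consist of the subsets of $E\setminus M$ with at most one element. Given $\mathcal A_r$:

1. Form all *candidates*, which are the unions of at most six pairwise disjoint members of $\mathcal A_r$.
2. For each $T$ with $|T|\le 8$ that is solved by some candidate, select the lightest such candidate.
3. Let $\mathcal A_{r+1}$ consist of the members of $\mathcal A_0$ and the selected sets.

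Stop after $2\lceil\log_2 n\rceil$ rounds. For each pair $u\neq v$, take the lightest member of the final family that solves $\{u,v\}$, if there is one, and output the corresponding perfect matching of $G-u-v$.

**Complexity.** Each $\mathcal A_r$ is a table with $O(n^8+m)$ entries. Store each entry as a bit vector together with its weight. The following operations have uniform constant-depth circuits of polynomial size:

- forming unions and testing disjointness;
- testing whether $F$ solves $T$;
- adding six integers;
- selecting the least of polynomially many integers, by comparing all pairs.

So one round has constant depth, and the procedure is in AC¹.

The selection rule gives the following at once.

> **(∗)** A good set that is a disjoint union of at most six members of $\mathcal A_r$ belongs to $\mathcal A_{r+1}$. In particular, a good set in $\mathcal A_r$ belongs to every later family.

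## 3. Correctness

**Proposition 4.** *Assume (N1)–(N3). If $G-u-v$ has a perfect matching, then $\mathrm{opt}(\{u,v\})\in\mathcal A_{2\lceil\log_2 n\rceil}$.*

If $M$ matches $u$ to $v$, then $\mathrm{opt}(\{u,v\})=\emptyset$ by (N3), and we are done. Assume it does not, and let $N$ be the minimum-weight perfect matching of $G-u-v$.

### 3.1 A cycle with non-crossing chords

The symmetric difference $M\triangle N$ consists of a $u$–$v$ path that begins and ends with $M$-edges, together with alternating cycles. Suppose $Z$ is such a cycle. Since $M\triangle Z$ is a perfect matching of $G$, (N2) and (N3) give $w(Z\setminus M)>0$. Then $N\triangle Z$ is lighter than $N$, which is impossible. So $M\triangle N$ is just the path.

Add a new edge $c_0=uv$ of weight $-w(N)$, and call the resulting graph $G^+$. Every perfect matching of $G^+$ has weight at least $0$. This follows from (N3) if it avoids $c_0$, and from the choice of $N$ if it contains $c_0$. Thus both $M$ and $N^+=N\cup\{c_0\}$ have minimum weight in $G^+$.

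Their symmetric difference is a single cycle $C$. List its edges in cyclic order as $c_0,c_1,\dots,c_\ell$. Here $\ell$ is odd, $3\le \ell<n$, and $c_i\in M$ exactly when $i$ is odd.

We use Edmonds' duality theorem ([Ed]; see [Sch, Chapters 25–26]).

> **Edmonds' theorem.** Let a graph with edge weights $w$ have a perfect matching. There are a laminar family $\mathcal L$ of odd vertex sets, containing all singletons, and real numbers $y_S$ for $S\in\mathcal L$, with $y_S>0$ whenever $|S|\ge3$, such that
> $$\sum_{S\in\mathcal L:\ e\in\delta(S)}y_S\le w(e)\quad\text{for every edge }e,\tag{1}$$
> and $\sum_{S\in\mathcal L} y_S$ is the minimum weight of a perfect matching.

Laminar means that any two members are nested or disjoint.

Apply the theorem to $G^+$. Every perfect matching $Q$ of $G^+$ satisfies
$$w(Q)\ \ge\ \sum_S y_S\,|Q\cap\delta(S)|\ \ge\ \sum_S y_S ,$$
and equality holds for $M$ and for $N^+$. Hence (1) is an equality for every edge of $M\cup N^+$. Also, for each $S\in\mathcal L$, the cut $\delta(S)$ contains exactly one edge $f_S$ of $M$ and exactly one edge $g_S$ of $N^+$.

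If $f_S=g_S$, then $\delta(S)$ misses $C$. Otherwise $\delta(S)\cap C=\{f_S,g_S\}$.

Define a graph $H$ on the indices $\{0,\dots,\ell\}$ by joining $i$ and $j$ when $\delta(S)\cap C=\{c_i,c_j\}$ for some $S\in\mathcal L$.

**Lemma 5.** *Cyclically consecutive indices are adjacent in $H$. There are no edges $ij$ and $i'j'$ of $H$ with $i<i'<j<j'$.*

*Proof.* The first statement comes from the singletons of $V(C)$.

Suppose $S$ and $S'$ give edges $ij$ and $i'j'$ with $i<i'<j<j'$. Deleting $c_i,c_{i'},c_j,c_{j'}$ cuts $C$ into four arcs, each containing a vertex. Along $C$, membership in $S$ changes exactly at $c_i$ and $c_j$, and membership in $S'$ changes exactly at $c_{i'}$ and $c_{j'}$. So each of $S\cap S'$, $S\setminus S'$ and $S'\setminus S$ contains one of the arcs. This contradicts laminarity. ∎

### 3.2 Parts with a small boundary are optimal

For $U\subseteq\{1,\dots,\ell\}$, put
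$$F(U)=\{c_i: i\in U,\ i\text{ even}\}\subseteq E\setminus M .$$
Let $\Gamma(U)$ be the set of indices outside $U$ that have an $H$-neighbor in $U$.

**Lemma 6.** *If $|\Gamma(U)|\le4$, then $F(U)$ is good.*

*Proof.* Write $F=F(U)$, and set
$$R=\{c_i: i\in U\cup\Gamma(U),\ i\text{ odd}\}\subseteq M,\qquad T=V(R)\setminus V(F).$$
Consecutive indices are adjacent in $H$, so $V(F)\subseteq V(R)$. Hence $F$ solves $T$, and $Q=F\cup(M\setminus R)$ is a perfect matching of $G-T$.

*Step 1: $|T|\le 8$.* A vertex $x\in T$ is the common end of some $c_i\in R$ and some $c_j$ with $j$ even and $j\notin U$. Either $i\in\Gamma(U)$, or $i\in U$ and then $j\in\Gamma(U)$. So $x$ is an end of one of the at most four edges indexed by $\Gamma(U)$.

*Step 2: $|Q\cap\delta(S)|\le1$ for every $S\in\mathcal L$.* Since $Q\subseteq M\cup N^+$, we have $Q\cap\delta(S)\subseteq\{f_S,g_S\}$. Suppose $f_S\ne g_S$ and $g_S\in Q$. Then $g_S\in F$, so its index lies in $U$. The index of $f_S$ is odd and is adjacent to it in $H$. Thus $f_S\in R$, and so $f_S\notin Q$.

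*Step 3: $Q$ is optimal.* Let $Q'$ be any perfect matching of $G-T$. For each $S\in\mathcal L$,
$$|Q'\cap\delta(S)|\equiv|S\setminus T|\equiv|Q\cap\delta(S)|\pmod 2 .$$
By Step 2, this gives $|Q'\cap\delta(S)|\ge|Q\cap\delta(S)|$. For singletons the two numbers are equal, and for all other $S$ we have $y_S>0$. Since (1) holds on $Q'$ and is an equality on $Q$,
$$w(Q')\ \ge\ \sum_S y_S\,|Q'\cap\delta(S)|\ \ge\ \sum_S y_S\,|Q\cap\delta(S)|\ =\ w(Q).$$
Therefore $F=\mathrm{opt}(T)$. ∎

### 3.3 Balanced assembly

Place $0,\dots,\ell$ in order at the corners of a convex polygon. By Lemma 5, $H$ extends to a triangulation of this polygon.

Call an integer interval $I=[i,j]$, with $i<j$, a *node* if $ij$ is a side or a diagonal of the triangulation. Write $\|I\|=j-i$ and $I^\circ=\{i+1,\dots,j-1\}$.

The nodes form a binary tree with root $[0,\ell]$ and leaves $[i,i+1]$. A non-leaf node $[i,j]$ has children $[i,k]$ and $[k,j]$, where $ikj$ is a triangle of the triangulation. We call $i,k,j$ its *corners*. A node counts as its own descendant.

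No edge of $H$ crosses an edge of the triangulation. So for each node $I$, all $H$-neighbors of indices in $I^\circ$ lie in $I$. This has two consequences.

- $\Gamma(I^\circ)$ contains only endpoints of $I$.
- If $J$ is a descendant of $I$, then $\Gamma(I^\circ\setminus J)$ contains only endpoints of $I$ and of $J$. Indeed, a neighbor of an index in $I^\circ\setminus J$ lies in $I$ and cannot lie in $J^\circ$.

By Lemma 6, all the sets $F(I^\circ)$ and $F(I^\circ\setminus J)$ are good.

**Lemma 7.** *For every $r\ge0$, the family $\mathcal A_{2r}$ contains*

- *(i) $F(I^\circ)$, for every node $I$ with $\|I\|\le2^r$;*
- *(ii) $F(I^\circ\setminus J)$, for every node $I$ and descendant $J$ with $\|I\|-\|J\|<2^r$.*

*Proof.* For $r=0$ all these sets are empty. Assume the statement for $r$. By (∗), the sets already obtained remain in all later families. Note also that $F(\{i\})\in\mathcal A_0$ for each index $i\ge1$.

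(i) Let $2^r<\|I\|\le2^{r+1}$. Choose a lowest descendant $K$ of $I$ with $\|K\|>2^r$. It is not a leaf, and its children satisfy $\|K_1\|,\|K_2\|\le2^r$. Also $\|I\|-\|K\|<2^r$.

The set $I^\circ$ is the disjoint union of
$$I^\circ\setminus K,\qquad K_1^\circ,\qquad K_2^\circ,$$
and at most three corners of $K$. So $F(I^\circ)$ is a disjoint union of at most six members of $\mathcal A_{2r}$. By (∗) it lies in $\mathcal A_{2r+1}$, and hence in $\mathcal A_{2r+2}$.

(ii) Let $2^r\le\|I\|-\|J\|<2^{r+1}$. On the tree path from $I$ to $J$, let $K$ be the lowest node with $\|I\|-\|K\|<2^r$. Then $K\ne J$. Let $K_1$ be its child on the path and $K_2$ its other child.

Since $\|I\|-\|K_1\|\ge2^r$, we have $\|K_1\|-\|J\|<2^r$. Also $\|K_2\|\le\|I\|-\|J\|<2^{r+1}$, so $F(K_2^\circ)\in\mathcal A_{2r+1}$ by the proof of (i).

The set $I^\circ\setminus J$ is the disjoint union of
$$I^\circ\setminus K,\qquad K_1^\circ\setminus J,\qquad K_2^\circ,$$
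and at most three corners of $K$. So $F(I^\circ\setminus J)$ is a disjoint union of at most six members of $\mathcal A_{2r+1}$. By (∗) it lies in $\mathcal A_{2r+2}$. ∎

Apply Lemma 7(i) to the root, with $r=\lceil\log_2n\rceil$. Since $F([0,\ell]^\circ)=N\setminus M=\mathrm{opt}(\{u,v\})$, this proves Proposition 4. ∎

### 3.4 Proof of Theorem 1

Whether or not (N3) holds, anything the procedure outputs for $u,v$ is a perfect matching of $G-u-v$. Together with Proposition 4, this proves (b).

For (a), let $G^{(i)}=(V,\,M\cup\{e_1,\dots,e_i\})$. For all $i$ in parallel, run the procedure on $G^{(i-1)}$. If it returns a matching for the two ends of $e_i$, add $e_i$ to obtain a perfect matching of $G$. If one of these matchings is lighter than $M$ for the original weights, output it. Otherwise declare $M$ optimal.

Suppose $M$ is not optimal in $G$, and take the least $i$ such that $M$ is not optimal in $G^{(i)}$. Then $i\ge1$ and $M$ is optimal in $G^{(i-1)}$. So every perfect matching of $G^{(i)}$ lighter than $M$ contains $e_i$. By (b), applied to $G^{(i-1)}$, the $i$-th run finds a lightest perfect matching of $G^{(i)}$ containing $e_i$. That matching is lighter than $M$. ∎

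## 4. Consequences for graphs

**Proof of Theorem 2(a).** Given a perfect matching $M$, put weight $1$ on $M$ and $0$ elsewhere. Then $M$ is unique if and only if it has minimum weight. Theorem 1(a) decides this in AC¹.

If $M$ is not given, we compute a candidate by determinants, as in [KVV, RV]. The determinant of the adjacency matrix, with edge multiplicities as entries, is congruent modulo $2$ to the number of perfect matchings. Indeed, the terms of a permutation and its inverse cancel unless the permutation is an involution, and the diagonal is zero.

Determinants are in NC² [Be]. So we can compute in NC² the set $M$ of edges $uv$ for which $G-u-v$ has an odd number of perfect matchings. If $G$ has exactly one perfect matching, that matching is $M$. Accept if and only if $M$ is a perfect matching and passes the uniqueness test. ∎

**Proof of Theorem 2(b).** Let $M_0$ be the given matching. Attach a new pendant vertex $x'$ to each exposed vertex $x$. In the resulting graph $G'$, the set $M_0$ and the pendant edges form a perfect matching $M$. Put weight $0$ on $M$ and $1$ elsewhere, so that $M$ has minimum weight.

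For distinct exposed vertices $x,y$, perfect matchings of $G'-x'-y'$ correspond to matchings $N$ of $G$ covering exactly $V(M_0)\cup\{x,y\}$. For each such $N$, the set $N\triangle M_0$ consists of an augmenting $x$–$y$ path and alternating cycles. Every augmenting $x$–$y$ path arises in this way with no cycles.

If $N$ has minimum weight, there are no cycles and the path has $2w(N)-1$ edges. So it is a shortest augmenting $x$–$y$ path. Apply Theorem 1(b) and minimize over $x,y$. If no augmenting path exists, $M_0$ is maximum by Berge's lemma. ∎

**Proof of Theorem 2(d).** Huang and Su [HS, Corollary 1.1] give a deterministic parallel algorithm, with $O(|E|)$ processors, that finds a matching of at least $1-\varepsilon$ times the maximum size. It takes time $O((\varepsilon^{-1}\log n)^a)$ for a constant $a$.

Run it with $\varepsilon=n^{-1/(a+1)}$. At most $\varepsilon n$ augmentations remain, and each takes polylogarithmic time by (b). The total time is $n^{a/(a+1)}\log^{O(1)}n$. ∎

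### Locally colored graphs

Following [DLTV], a *local coloring* assigns a color $\mathsf c(e,v)$ to each edge $e$ at each of its ends $v$. A path or cycle has a *cusp* at $v$ if it has two edges at $v$ and they have the same color there. Paths are simple and have distinct ends. Cycles are simple, and may consist of two parallel edges.

**Lemma 8.** *In a locally colored graph with integer weights in binary, one can decide in AC¹ whether there is a cusp-free cycle of negative weight. If there is none, one can find in AC¹ a minimum-weight cusp-free path between any two vertices, or report that there is no cusp-free path between them.*

*Proof.* We use a standard kind of gadget (compare [Sz]). Build a graph $G'$ with a perfect matching $M$ as follows.

- For each vertex $v$ and color $\alpha$, create an $M$-edge $v_\alpha v'_\alpha$.
- For each $v$, create an $M$-edge $v^1v^2$, and join both $v^1$ and $v^2$ to every $v'_\alpha$.
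- For each original edge $e=uv$, create an *external* edge from $u_{\mathsf c(e,u)}$ to $v_{\mathsf c(e,v)}$, of weight $w(e)$.

All edges that are not external have weight $0$.

In a perfect matching, $v_\alpha$ is matched externally exactly when $v'_\alpha$ is matched to $v^1$ or $v^2$. So there is either no external edge at $v$, or there are two, of different colors at $v$. Each such choice extends inside the gadget. Thus the sets of external edges of perfect matchings are exactly the vertex-disjoint unions of cusp-free cycles. Hence $M$ has minimum weight if and only if there is no negative cusp-free cycle.

In $G'-s^1-t^1$, exactly one external edge is used at $s$, and exactly one at $t$. So the sets of external edges are exactly the vertex-disjoint unions of one cusp-free $s$–$t$ path and some cusp-free cycles. If no cusp-free cycle is negative, the path in a minimum-weight solution has minimum weight. Apply Theorem 1, and extract the path in logspace. ∎

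**Theorem 2(c)** is the case $\mathsf c(e,v)=e$, in which there are no cusps.

With all weights $-1$, Lemma 8 tests for a cusp-free cycle. With all weights $0$, it tests for a cusp-free path.

## 5. Sequentialization in parallel

A vertex is *splitting* if every cycle through it has a cusp at it. Finding one splitting vertex at a time could take linearly many rounds. We show that a single sorting step gives a complete elimination order.

We need three notions from [DLTV].

- A pair $(v,\alpha)$ is a *cusp-point* if two distinct edges have color $\alpha$ at $v$.
- A path *leaves* $(v,\alpha)$ if it is cusp-free, starts at $v$, and its first edge has a color other than $\alpha$ at $v$.
- We write $(v,\alpha)\lhd(u,\beta)$ if there is a path $p$ that leaves $(v,\alpha)$ and ends at $u$ with color $\beta$, such that no path leaving $(u,\beta)$ ends on $p$.

> **Parametrized Local Yeo Theorem** [DLTV, §3]. The relation $\lhd$ is a strict partial order. Suppose there is no cusp-free cycle, and let $P$ be a set of vertex–color pairs containing all cusp-points. Then the vertex of any $\lhd$-maximal element of $P$ is splitting.

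Let $G$ have no cusp-free cycle. Let $P$ contain all cusp-points and at least one pair at each vertex. Let $X(v,\alpha)$ be the set of last vertices of the paths of $G$ that leave $(v,\alpha)$, and put
$$\rho(v)=\min\{|X(v,\alpha)|:(v,\alpha)\in P\}.$$
Sort the vertices as $v_1,\dots,v_n$ by nondecreasing $\rho$. Let $(v_i,\alpha_i)\in P$ attain $\rho(v_i)$, and let $G_i$ be the subgraph induced by $v_i,\dots,v_n$.

This ordering is computable in AC¹. To test whether $x\in X(v,\alpha)$, delete the edges that have color $\alpha$ at $v$ and apply Lemma 8.

**Lemma 9.** *For every $i$, the pair $(v_i,\alpha_i)$ is maximal, for the order $\lhd$ of the graph $G_i$, among the pairs of $P$ with vertex in $G_i$. Consequently $v_i$ is splitting in $G_i$.*

*Proof.* Use induction on $i$, so that $v_j$ is splitting in $G_j$ for all $j<i$.

*Claim: a cusp-free path $q$ of $G$ whose ends lie in the same component of $G_i$ is contained in $G_i$.*

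Otherwise, take the least $j<i$ with $v_j$ on $q$. Then $q$ lies in $G_j$ and has $v_j$ as an inner vertex. Its two edges $e,f$ at $v_j$ have different colors there. Their other ends are connected in $G_j-v_j$: follow $q$ to its two ends, and join those within $G_i$. So $G_j$ has a cycle through $e$ and $f$, and this cycle has no cusp at $v_j$. This contradiction proves the claim.

Now suppose that $(v_i,\alpha_i)\lhd(u,\beta)$ holds in $G_i$, with $(u,\beta)\in P$ and witnessing path $p$. Let $q$ be any path of $G$ that leaves $(u,\beta)$.

Suppose $q$ met $p$ at a vertex $z\ne u$. By the claim, the part of $q$ from $u$ to $z$ would lie in $G_i$, contradicting the choice of $p$. So $p$ followed by $q$ is a path. It has no cusp at $u$, and therefore it leaves $(v_i,\alpha_i)$.

This shows that $X(u,\beta)\subseteq X(v_i,\alpha_i)$. The inclusion is strict, because $u$ belongs only to the second set. Hence $\rho(u)<\rho(v_i)$, which is impossible for a vertex $u$ of $G_i$.

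The last assertion follows from the Parametrized Local Yeo Theorem, applied to $G_i$. ∎

**Proof of Theorem 3(a).** Use Lemma 8 for the decision. For the ordering, use Lemma 9 with $P$ the set of all pairs. ∎

**Proof of Theorem 3(b).** We use the closed proof structures of [DLTV, §5]. These are directed acyclic graphs with vertices labeled ax, cut, ⊗ or ⅋, and edges labeled by formulas. The incoming edges of a vertex are its premises, and the outgoing edges are its conclusions. Every edge has a source. Edges without a target are the conclusions of the structure, and lie on no path.

Choose a local coloring with three colors in which two edges have the same color at a vertex exactly when they are the two premises of a ⅋. The cusp-free cycles are then exactly the switching cycles. A structure comes from an MLL+Mix derivation if and only if it has no switching cycle [DR, FR, DLTV]. So correctness is in AC¹ by Lemma 8.

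For a correct structure, let $P$ consist of the pairs $(v,\alpha)$ such that no conclusion of $v$ has color $\alpha$ at $v$. This is the choice used in [DLTV] to obtain terminal vertices. It contains all cusp-points and a pair at each vertex. Compute the ordering of Lemma 9.

*No conclusion of $v_i$ has its target in $G_i$.* Suppose a conclusion $e$ has target $u$ in $G_i$, and let $\beta=\mathsf c(e,u)$. Then $(u,\beta)\in P$, and the one-edge path $e$ leaves $(v_i,\alpha_i)$. A path leaving $(u,\beta)$ and ending at $v_i$ would form a cusp-free cycle with $e$, since no other edge has the color of $e$ at $v_i$. So $(v_i,\alpha_i)\lhd(u,\beta)$ in $G_i$, contrary to Lemma 9.

Thus every edge with a target goes from a later vertex to an earlier one. Let $D_i$ be the component of $v_i$ in $G_i$. It contains the sources of all premises of its vertices. Together with its outgoing edges, it is therefore a closed proof structure in which $v_i$ is terminal.

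Each component of $D_i-v_i$ equals $D_j$, where $j>i$ is the least index in that component. So the following rules define a derivation of each $D_i$ from derivations of later ones.

- If $v_i$ is an axiom, it is the only vertex of $D_i$. Use the axiom rule.
- If $v_i$ is a ⊗ or a cut, then $D_i-v_i$ has exactly two components, one for each premise, because $v_i$ is splitting. Apply the corresponding rule to their derivations.
- If $v_i$ is a ⅋, then $D_i-v_i$ has one or two components. Join them by Mix if there are two, and apply the ⅋ rule.

Finally, join the components of the whole structure by Mix, using the nullary Mix rule if the structure is empty.

Every rule, its conclusion sequent and the pointers to its premises can be read off from the connected components of $G_1,\dots,G_n$. These components are computed in parallel in AC¹. ∎

## 6. What is not proved

We do not show that perfect matching in general graphs is in NC. Theorem 2(b) performs one augmentation at a time. It does reduce that problem to finding, in NC, a matching within a polylogarithmic additive error of the maximum.

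Testing the uniqueness of a given perfect matching contains digraph acyclicity, so it is NL-hard. Whether this problem and MLL+Mix correctness lie in NL remains open. The polynomial size of our circuits is very large, and we have not tried to reduce it.
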